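\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\eps}{\epsilon}
\newcommand{\de}{\partial}
\newcommand{\Vol}{\mathcal V}
\newcommand{\F}{\mathcal F}
\newcommand{\cT}{\mathcal T}
\newcommand{\fA}{\mathfrak A}
\newcommand{\fb}{\mathfrak b}
\newcommand{\beps}{\boldsymbol\epsilon}
\newcommand{\blam}{\boldsymbol\lambda}
\newcommand{\ap}{\mathrm{ap}}
\renewcommand{\div}{\operatorname{div}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\begin{document}
\title{Rising and expanding bubble rings}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We construct solutions of the three-dimensional free-boundary Euler equations with gravity that are global forward in time and describe a toroidal gas bubble rising through an unbounded liquid. Volume, circulation, gravity and surface tension are arbitrary, and the surface tension may vanish. The radius of the ring grows like $t^{1/2}$, as predicted by Turner and Pedley, and its speed obeys the Kelvin--Hicks formula at every instant. The free surface stays smooth and embedded, while its area and curvature tend to infinity. The proof combines the Nash--Moser theorem on an infinite time interval with an adiabatic invariant for the waves on the core.
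\end{abstract}

\section{Introduction}

Air released under water can roll up into a toroidal bubble around which the liquid circulates. Such bubble rings are blown by divers and dolphins, and they were studied in the laboratory by Walters and Davidson \cite{WD}. They do not move rigidly: on its way up, a ring becomes wider, thinner and slower.

The classical explanation was given by Turner \cite{Turner} for buoyant vortex rings and by Pedley \cite{Pedley} for toroidal bubbles. A thin ring of radius $R$ and circulation $\Gamma$ has impulse $\pi\Gamma R^2$. Buoyancy increases the impulse at the constant rate $g\Vol$, where $\Vol$ is the volume, and $\Gamma$ is conserved. Hence $R$ should grow like $t^{1/2}$. Simulations and refined models can be found in \cite{LM,RR}. This reasoning presupposes that the core survives and stays nearly circular, although it is stretched without bound and turns over infinitely often.

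The rigorous theory has concentrated on rigid motions without gravity. Thin steady vortex rings go back to Fraenkel \cite{Fraenkel}. Thin steady hollow rings, first studied by Hicks \cite{Hicks}, were constructed by Meyer and Seis \cite{MS}, who also allow for surface tension and an interior fluid. Near-spherical bubbles and a non-existence result for thick rings are contained in \cite{MNS,GNS,HS}. Gravity cannot be restored in the construction of \cite{MS} by perturbation, since the growth of the impulse is incompatible with a travelling wave.

For the time-dependent free-boundary problem in three dimensions, the classical global results concern small perturbations of a flat surface \cite{GMS,Wu,DIPP}. Hollow vortices and tubular cavities that collapse in finite time were found in \cite{CWW,LY}. For the Euler equations without a free surface, the long-time behaviour of a single ring is studied in \cite{GJZ}, and expanding pairs of colliding rings are constructed in \cite{Coll}. We are not aware of an earlier existence theorem for a buoyant bubble ring on an infinite time interval. The purpose of this paper is to prove one.

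\subsection{Original mathematical description}

Let $\mathcal D(t)\subset\R^3$ be the bubble, $\mathcal S(t)$ its boundary and $n$ the normal pointing into the liquid. The liquid has unit density, and the gas is massless and incompressible. Thus
\begin{align}
\de_tu+u\cdot\nabla u+\nabla p=-ge_z,\qquad \div u&=0&&\text{in }\R^3\setminus\overline{\mathcal D(t)},\label{E1}\\
\text{normal velocity of }\mathcal S(t)&=u\cdot n&&\text{on }\mathcal S(t),\label{E2}\\
p&=p_{\rm gas}(t)-\sigma H&&\text{on }\mathcal S(t),\label{E3}\\
|\mathcal D(t)|=\Vol,\qquad u\to0,\qquad p+gz&\to0&&\text{as }|x|\to\infty.\label{E4}
\end{align}
Here $H$ is the sum of the principal curvatures, positive for convex bubbles, and $p_{\rm gas}$ is the multiplier of the volume constraint. This is the hollow vortex model of \cite{MS} with gravity added. We consider irrotational axisymmetric flows without swirl. Points of the meridional half plane are written as $(z,r)$, and $\Gamma$ is the counter-clockwise circulation around the cross-section in these coordinates. For $\Gamma>0$, the liquid passes upwards through the hole of the ring.

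We first state the result in physical terms. A more detailed version is Theorem~\ref{T2}.

\begin{theorem}[Physical formulation]\label{T1}
Let $g,\Gamma,\Vol>0$ and $\sigma\ge0$. There exist $t_0>0$ and an axisymmetric irrotational solution of \eqref{E1}--\eqref{E4} on $[t_0,\infty)$ with circulation $\Gamma$, which is smooth up to the boundary and has finite kinetic energy at each time. Its free surface is an embedded torus with cross-section
\[
\big\{(Z(t),R(t))+a(t)\,(1+\eta(t,\alpha))(\cos\alpha,\sin\alpha)\big\},\qquad 2\pi^2Ra^2=\Vol .
\]
As $t\to\infty$, it holds that
\begin{align}
R^2&=\frac{g\Vol}{\pi\Gamma}\,t+O(t^{-1/2}\log^3t),\label{lawR}\\
\frac{dZ}{dt}&=\frac{\Gamma}{4\pi R}\Big(\log\frac{8R}{a}-\frac12\Big)+\frac{\pi\sigma a}{\Gamma R}+O(t^{-2}\log^3t),\label{lawZ}
\end{align}
and $\|\eta(t)\|_{C^k}=O(t^{-3/2}\log^2t)$ for every $k$.
\end{theorem}

Formula \eqref{lawR} is the law of Turner and Pedley. Formula \eqref{lawZ} says that the ring rises at each instant with the speed of the steady ring of the same dimensions \cite[Theorem~1.3]{MS}. In particular, $Z$ grows like $t^{1/2}\log t$. The area of the surface, its curvature and the speed of the liquid on it all grow like $t^{1/4}$.

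No smallness or non-resonance condition is imposed on the parameters. This is worth noting if $\sigma>0$, because the Weber number then tends to infinity and crosses infinitely many of the values that are excluded in \cite{MS}. The ring is already thin at the initial time $t_0$. We show that linearised axisymmetric irrotational perturbations grow at most polynomially. We make no claim about nonlinear stability or about perturbations without symmetry.

\subsection{An evolution problem on the boundary}

We choose the units of length and time such that $\Gamma=2\pi$ and $\Vol=2\pi^2$. Let $X(t,\alpha)$, $\alpha\in\T=\R/2\pi\mathbb Z$, parametrise the boundary of the cross-section counter-clockwise. We write $b\wedge b'=b_1b_2'-b_2b_1'$ and define the outer normal $\bar N$ by $b\cdot \bar N=b\wedge X_\alpha$.

Given a function $\gamma$ on $\T$, let $\psi$ be the finite-energy solution of
\begin{equation}\label{psi}
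\div\Big(\frac1r\nabla\psi\Big)=0\ \text{ outside }X,\qquad -\frac1r\nabla\psi\cdot\bar N=\gamma\ \text{ on }X,\qquad\psi=0\ \text{ on }\{r=0\}.
\end{equation}
Then $u=r^{-1}(\de_r\psi,-\de_z\psi)$ is an irrotational, incompressible and decaying flow with
\[
u\cdot X_\alpha=\gamma,\qquad r\,u\cdot\bar N=\de_\alpha(\psi\circ X).
\]
We take $\gamma=1+\phi_\alpha$, where $\phi$ has zero mean, and we set
\begin{equation}\label{res}
\bar E_1=r(X_t-u)\cdot\bar N,\qquad \bar B=\phi_t-u\cdot X_t+\tfrac12|u|^2+gz-\sigma H .
\end{equation}
Let $\Phi$ be the multivalued potential of $u$ that vanishes at infinity. Up to a function of time, $\bar B$ is the trace of $\Phi_t+\frac12|u|^2+gz-\sigma H$. Hence, if $\bar E_1=0$ and $\de_\alpha\bar B=0$, then $u$ and $p=-\Phi_t-\frac12|u|^2-gz$ solve \eqref{E1}--\eqref{E3}, and the volume is constant in time.

\subsection{The perturbative setting}

With $e=(\cos\alpha,\sin\alpha)$ and $e^\perp=e_\alpha$, we make the ansatz
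\[
X=(Z,R)+ay,\qquad y=(1+\eta)e,\qquad R=a^{-2},\qquad dt=a^2\,d\tau .
\]
The new time $\tau$ counts the turns of the core. The aspect ratio, its logarithm and the inverse Weber number are
\[
\eps=a/R=a^3,\qquad \ell=\log(1/\eps),\qquad\beta=\sigma a .
\]
We define the velocity $c$ of the frame by $\de_\tau(Z,R)=ac$, so that
\begin{equation}\label{kappa}
a_\tau=\kappa a,\qquad\kappa=-\tfrac12\eps c_2 .
\end{equation}
Let $v=a\,u\circ X$, $N=\bar N/a$, $\hat H=aH$, $\hat r=1+\eps y_2$ and $\dot y=c+\kappa y+\eta_\tau e$. After multiplication by $a^2$, and up to a function of time in the second entry, the quantities \eqref{res} become
\[
E_1=\hat r(\dot y-v)\cdot N,\qquad B=\phi_\tau-v\cdot\dot y+\tfrac12|v|^2+g\eps y_1-\beta\hat H .
\]
Denoting by $\Pi$ the projection onto functions of zero mean, we have to solve
\begin{equation}\label{main}
E_1=0,\qquad \Pi B=0,\qquad\int_{\text{inside }y}\hat r\,dy=\pi .
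\end{equation}

\begin{theorem}\label{T2}
Let $g>0$ and $\sigma\ge0$. There exist $T>0$, a frame $(a,c)$ satisfying \eqref{kappa} and $3g\tau\eps^2\to2$, and a smooth solution $(\eta,\phi)$ of \eqref{main} on $[T,\infty)\times\T$ with the following properties.
\begin{enumerate}
\item The functions $\eta,\phi,c$ have complete asymptotic expansions in $\eps$, $\beta$ and $\ell$. In particular, $\eta=O(\eps^2\ell^2)$ and $\phi=O(\eps\ell)$ in every $C^k(\T)$, and
\begin{equation}\label{c}
c=\frac\eps2\Big(\log\frac8\eps-\frac12+\beta,\ g\Big)+O(\eps^3\ell^3).
\end{equation}
\item Suppose that the difference between $(\eta,\phi)$ and another smooth solution in the same frame decays, with all derivatives, faster than any power of $\tau$. Then both agree for large $\tau$.
\item There is a constant $C$ such that every smooth solution of the first two equations in \eqref{main}, linearised about $(\eta,\phi)$, satisfies
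\[
\|(\delta\eta,\delta\phi)(\tau)\|_{H^{-1/4}}\le C\tau^C\|(\delta\eta,\delta\phi)(T)\|_{H^{1/4}}.
\]
\end{enumerate}
\end{theorem}

\subsection{Strategy of the proof}

We first solve \eqref{main} up to an error that decays faster than any power of $\tau$. This error is then removed by solving backwards from $\tau=\infty$. Backward constructions of this type were used for water waves in \cite{MRT} and for planar vortices in \cite{DPMP}.

The main task is to show that the linearised flow grows at most polynomially. The ring differs from a straight hollow vortex by terms of order $\eps\sim\tau^{-1/2}$, so that a direct energy estimate yields only a bound like $\exp(C\sqrt\tau)$. Even the second-order terms, of size $\tau^{-1}\log^2\tau$, are too large. The Hamiltonian is of no help, because it is indefinite at the Weber numbers that occur.

Instead, we correct the wave action. On the straight vortex, waves have the frequencies $m\pm\Lambda_m$, where $\Lambda_m^2=|m|(1+\beta(m^2-1))$. Resonances between waves of the same family do not change the total action. Waves of opposite families resonate if $\Lambda_m+\Lambda_n=m-n$. By rotational covariance, terms of order $\eps^j$ couple only modes with $|m-n|\le j$, and since $\eps^3$ is integrable, only $j\le2$ matters. In this range there is a single resonance, $(m,n)=(1,-1)$, whatever the value of $\beta$. It belongs to the translations of the core, which we control by the invariance of the problem under translations in $z$ and $t$. The non-resonant couplings are removed by solving an operator Riccati equation. Higher derivatives are estimated by differentiating in $\tau$, as the problem is almost autonomous.

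Several ingredients are borrowed. The expansion of the kernel and its use modulo constants come from \cite{MS}. The combination of the good unknown with the Nash--Moser theorem is due to Alinhac \cite{Alinhac} and, for water waves, to Lannes \cite{Lannes}. Straightening the transport and decoupling the two families of waves are familiar steps in KAM theory, see \cite{BBHM}. The derivation of regularity from equivariance goes back to \cite{EM}.

\section{Preliminaries and notation}

\subsection{Notation}

We write $D=-i\de_\alpha$. By $[w]_n=[w]_n(\tau)$ we denote the $C^n$ norm of $w$ on $[\tau,\tau+1]\times\T$. A function is \emph{negligible} if $[w]_n$ decays faster than any power of $\tau$ for every $n$. Constants may depend on $g$ and $\sigma$, but not on $\tau$ or on the large initial time $T$. In Section~\ref{S:lin}, a dependence on the order of differentiation is shown by a subscript.

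Operators on $\T$ are identified with their matrices in the Fourier basis. The norm
\[
\|Y\|_{\fA_k}=\sum_{j\in\mathbb Z}(1+|j|)^k\sup_{m-n=j}|Y_{mn}|
\]
defines a Banach algebra $\fA_k$ of bounded operators on $L^2(\T)$. We use the same notation on functions of zero mean, where $m,n\ne0$. If a positive weight satisfies $\mu_m\le C(1+|m-n|)^s\mu_n$, then conjugation by $\mu$ is bounded from $\fA_{k+s}$ to $\fA_k$.

\subsection{Equivariant maps and asymptotic series}\label{S:series}

Rotations act on functions by translation in $\alpha$, on vectors in the usual way, on curves by both simultaneously, on operators by conjugation, and trivially on scalars. The circle $e$ is invariant. To make \eqref{main} equivariant, we treat the vectors
\begin{equation}\label{vec}
\beps=(0,\eps),\qquad\blam=(0,\eps\ell),\qquad\boldsymbol g=(g\eps,0)
\end{equation}
as independent parameters. For instance, $\hat r=1+\beps\cdot y$ and $\kappa=-\beps\cdot c/2$.

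\begin{lemma}\label{L:chain}
Let $F$ be a smooth equivariant map from an open subset of a finite product of spaces $C^d(\T)$, $\R^2$ and $\R$ to $C^0(\T)$ or $\fA_k$. Let $U(\tau)$ be smooth, with $[U]_{d+1}$ bounded and with values in a fixed closed subset of the domain. Then all derivatives of $F(U)$ of order $n$ with respect to $\tau$ and to the rotations are bounded by $C_n(1+[U]_{n+d+1})$. For $d^jF(U)[h_1,\dots,h_j]$, the corresponding bound is
\[
C_{n,j}\Big((1+[U]_{n+d+1})\prod_i[h_i]_d+\sum_i[h_i]_{n+d}\prod_{l\ne i}[h_l]_d\Big).
\]
\end{lemma}

\begin{proof}
By equivariance, all derivatives fall on the arguments. The values of $U$ lie in a compact subset of the domain, on which each differential of $F$ is bounded. The claim follows from the chain rule and the interpolation inequalities for $C^n$ norms.
\end{proof}

Let $\mathcal W_j$ denote the elements whose Fourier decomposition under the rotations contains only the frequencies $-j,-j+2,\dots,j$. For operators, the frequency of the entry $Y_{mn}$ is $m-n$. Equivariant bilinear maps send $\mathcal W_i\times\mathcal W_j$ to $\mathcal W_{i+j}$. An \emph{admissible series} is a formal sum
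\[
\sum_{j\ge1,\ k\ge0}\eps^j\beta^kf_{jk}(\ell),
\]
where $f_{jk}$ is a polynomial of degree at most $j$ with coefficients in $\mathcal W_j$. The vectors \eqref{vec} are admissible. The class is preserved by $\de_\alpha$ and by $a\de_a=3\eps\de_\eps+\beta\de_\beta-3\de_\ell$. It is also preserved by insertion into the Taylor series of a smooth equivariant map about an invariant point, once the value at that point is subtracted.

A function of $a$ is \emph{admissible} if it is asymptotic to such a series as $a\to0$, with all derivatives $a\de_a$ and $\de_\alpha$. By Borel's lemma, each admissible series belongs to an admissible function.

We will have $a\sim\tau^{-1/6}$ and $\kappa=O(\tau^{-1})$. We say that $f(\tau)$ has \emph{property} (P) in a given norm if
\[
f=f_1+f_2+f_3,\qquad\|f_3\|\lesssim\tau^{-8/7},\qquad\|\de_\tau f\|\lesssim\tau^{-1},
\]
where $f_j$, for $j=1,2$, has norm $O(\eps^j\ell^j)$ and only frequencies of modulus at most $j$. Admissible functions have this property: we put the terms $\eps\beta^k$ with $k\le3$ into $f_1$ and the term $\eps^2$ into $f_2$, and the rest is $O(a^7\ell^2)$. By Taylor's formula, (P) is preserved by smooth equivariant maps that vanish at the origin. It is also stable under perturbations that are $O(\tau^{-2})$ together with their time derivative.

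\subsection{A tame space}

Let $\F$ be the space of negligible functions on $[T,\infty)\times\T$, and let $\F_0$ consist of those of zero mean. For a number $K\ge1$ that will be fixed in Section~\ref{S:high}, we use the grading
\[
\|w\|_n=\sup_{\tau\ge T}\big(\tau^{Kn}[w]_n+\tau^{(K+4)n}[w]_0\big).
\]
By interpolation,
\begin{equation}\label{interp}
\tau^{Kn+4(n-j)}[w]_j\le C_n\|w\|_n\qquad\text{for }0\le j\le n .
\end{equation}

These spaces are tame in the sense of Hamilton \cite[Section II.1.3]{Hamilton}. Indeed, extend $w$ across $\tau=T$ by Seeley's operator, localise it to intervals $(j-1,j+1)$ with $j\in\mathbb N$, and expand each piece into a Fourier series in $(\tau,\alpha)$ with coefficients $w_{jk}$, $k\in\mathbb Z^2$. Set $\lambda_{jk}=j^K(1+|k|)+j^{K+4}$. Since $\sum\lambda_{jk}^{-4}<\infty$, this exhibits $\F$ as a tame direct summand of the sequence space with norms $\sum\lambda_{jk}^n|w_{jk}|$, which is tame.

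\section{Geometric lemmata}\label{S:geo}

In this section we linearise \eqref{res} about a pair $(X,\phi)$ that need not be a solution. With a variation $(\delta X,\delta\phi)$ we associate the good unknowns
\[
\nu=r\,\delta X\cdot\bar N,\qquad\chi=\delta\phi-u\cdot\delta X .
\]
Let $\psi'$ and $u'$ be the stream function and the velocity that \eqref{psi} produces from the datum $\chi_\alpha$, and set $\bar G\chi=-r\,u'\cdot\bar N$. By Green's formula, $\bar G$ is symmetric in $L^2(d\alpha)$. It is a Dirichlet-to-Neumann operator, and thus elliptic of order one.

Suppose that $X=(Z,R)+\varrho e$. We decompose $u-X_t=\bar VX_\alpha+be$. Then $\bar E_1=-r\varrho b$, and we may replace $\bar B$ by $\bar E_2=\bar B-b\,u\cdot e$ without changing the solutions.

\begin{lemma}\label{L:lin}
For radial variations $\delta X=\delta\varrho\,e$, it holds that
\[
\delta\bar E_1=\nu_t+(\bar V\nu)_\alpha+\bar G\chi,\qquad
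\delta\bar E_2-\frac{u\cdot e}{r\varrho}\,\delta\bar E_1=\chi_t+\bar V\chi_\alpha-\bar A\nu,
\]
where
\[
\bar A\nu=\sigma\,\delta H-\big((\de_t+\bar V\de_\alpha)(u\circ X)+ge_z\big)\cdot\delta X-b\,(u\cdot e)\frac{\delta(r\varrho)}{r\varrho}.
\]
The operator $\bar A$ is symmetric in $L^2(d\alpha)$. It is the sum of $-\sigma\de_\alpha(r^{-1}|X_\alpha|^{-3}\de_\alpha)$ and a multiplication operator.
\end{lemma}

\begin{proof}
We vary the identity $u\cdot X_\alpha=1+\phi_\alpha$ and use that $\nabla u$ is symmetric. This shows that the Eulerian variation of $u$ has tangential component $\chi_\alpha$, so it equals $u'$. Next,
\begin{align*}
\delta(rX_t\wedge X_\alpha)&=\de_t(r\,\delta X\wedge X_\alpha)-\de_\alpha(r\,\delta X\wedge X_t),\\
\delta\,\de_\alpha(\psi\circ X)&=-\bar G\chi+\de_\alpha(r\,u\wedge\delta X).
\end{align*}
The difference is $\nu_t+\de_\alpha(r\,\delta X\wedge(u-X_t))+\bar G\chi$. For radial variations we have $r\,\delta X\wedge(u-X_t)=\bar V\nu$, which gives the first formula.

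Writing $\delta u=\delta(u\circ X)$, we find
\[
\delta\bar B=\chi_t+\big(\de_t(u\circ X)+ge_z\big)\cdot\delta X+(u-X_t)\cdot\delta u-\sigma\delta H,
\]
and $X_\alpha\cdot\delta u=\chi_\alpha+\de_\alpha(u\circ X)\cdot\delta X$. The term $b\,e\cdot\delta u$ cancels in $\delta\bar E_2$. The second formula follows by inserting the variation of $b=-\bar E_1/(r\varrho)$.

Finally, the normal displacement is $\nu/(r|X_\alpha|)$, and the surface measure is a multiple of $r|X_\alpha|d\alpha$. Up to terms of order zero, $\delta H$ is minus the Laplace--Beltrami operator of the normal displacement. This gives the form of $\bar A$.
\end{proof}

\begin{lemma}\label{L:tan}
For tangential variations $\delta X=fX_\alpha$, $\delta\phi=f\gamma$, it holds that $\nu=\chi=0$, $\delta\bar E_1=\de_\alpha(f\bar E_1)$, and $\delta\bar B=f\de_\alpha\bar B$ modulo functions of time.
\end{lemma}

\begin{proof}
Such a variation is generated by a reparametrisation, under which $\bar E_1$ transforms as a density and $\bar B$ as a function.
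\end{proof}

We denote by $V,G,A,E_2$ the barred quantities multiplied by $a^2$. Since $Ra^2=1$, we have $\nu=\hat r(1+\eta)\delta\eta$ and $\chi=\delta\phi-(v\cdot e)\delta\eta$, and Lemma~\ref{L:lin} becomes
\begin{equation}\label{lin}
\delta E_1=\nu_\tau+(V\nu)_\alpha+G\chi,\qquad\delta E_2-\frac{v\cdot e}{\hat r(1+\eta)}\,\delta E_1=\chi_\tau+V\chi_\alpha-A\nu .
\end{equation}
Here $A=-\beta\de_\alpha a_2\de_\alpha+a_0$. The coefficients $V,a_2,a_0$ are smooth equivariant expressions in $\eta,v$, the parameters and finitely many derivatives. On the straight vortex, where $\eps=0$, $c=0$, $y=e$ and $v=e^\perp$, we have $\de_\alpha v=-e$ and $\delta\hat H=-\nu_{\alpha\alpha}-\nu$. Therefore, $V=1$ and $A$ equals
\[
A_0=1+\beta(D^2-1).
\]

\section{The exterior problem}

The rescaled velocity is determined by its tangential component $v\cdot y_\alpha=\gamma$ and its normal component $\hat r\,v\cdot N=:\cT\gamma$. Moreover, $G=-\cT\de_\alpha$. We study $\cT$ for general parametrised curves $y$.

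\begin{proposition}\label{P:T}
The operator $\cT$ is the value at \eqref{vec} of an equivariant map $\cT(y,\beps,\blam)$, which is defined on a neighbourhood of $(e,0,0)$ in $C^6(\T;\R^2)\times\R^4$. For every $k$, this map is smooth from $C^{k+8}\times\R^4$ to $\fA_k$. At $(e,0,0)$ it equals $\de_\alpha|D|^{-1}\Pi$, and for $y=e$,
\begin{equation}\label{T1exp}
\cT1=\eps\Big(\log\frac8\eps-\frac12\Big)\cos\alpha+O(\eps^2\ell^2).
\end{equation}
\end{proposition}

\begin{proof}
The fundamental solution of $-\div(r^{-1}\nabla\cdot)$, divided by $R$, is
\[
\hat K(y,y')=\frac{\sqrt{\hat r\hat r'}}{2\pi}F\Big(\frac{\eps^2|y-y'|^2}{\hat r\hat r'}\Big),\qquad F(s)=\log\frac8{\sqrt s}-2+f_1(s)+f_2(s)\log s,
\]
where $f_1,f_2$ are smooth near $0$ and vanish there \cite[Lemma 5.1]{MS}. Let $\mathcal K$ and $\mathcal K'$ be the operators on $\T$ with kernels $\hat K$ and $N'\cdot\nabla_{y'}\hat K/\hat r'$. Green's representation formula and the jump relation show that $\hat\psi=\psi\circ X/R$ satisfies
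\[
(\tfrac12-\mathcal K')\hat\psi=\mathcal K\gamma,\qquad\text{and}\qquad\mathcal K'1=-\tfrac12 .
\]
Hence $\cT=\de_\alpha(\frac12-\Pi\mathcal K')^{-1}\Pi\mathcal K$, provided that the inverse exists on functions of zero mean.

\medskip\noindent\textbf{Step 1. Smoothness.} We have $\hat K=k_1(\ell-\log|y-y'|)+k_2$, where $k_1,k_2$ are smooth functions of $(\eps y_2,\eps y_2',\eps^2|y-y'|^2)$ and $k_1(0)=1/2\pi$. The constant $\ell/2\pi$ contributes neither to $\Pi\mathcal K$ nor to $\mathcal K'$, so we drop it. By Taylor's formula, $\ell(k_1-1/2\pi)$ is a combination of $\blam\cdot y$, $\blam\cdot y'$ and $\blam\cdot\beps|y-y'|^2$ with coefficients that are smooth functions of $(\beps\cdot y,\beps\cdot y',|\beps|^2|y-y'|^2)$. This defines the equivariant extension.

For $y$ near $e$ in $C^6$, the functions
\[
\log\frac{|y(\alpha)-y(\alpha')|}{|e(\alpha)-e(\alpha')|}\qquad\text{and}\qquad\frac{(y(\alpha)-y(\alpha'))\cdot N(\alpha')}{|y(\alpha)-y(\alpha')|^2}
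\]
depend smoothly on $y$ with values in $C^4(\T^2)$. Both kernels are thus of the form $p\log|e-e'|+q$, where $p,q\in C^4(\T^2)$ depend smoothly on $(y,\beps,\blam)$.

Convolution with $-\frac1{2\pi}\log|e-e'|$ is the multiplier $\frac12|D|^{-1}\Pi$. Expanding $p$ into a Fourier series, we see that the above kernels map $L^2$ to $H^1$, with norm controlled by $\|p\|_{C^4}+\|q\|_{C^4}$. At $(e,0,0)$ we have $\Pi\mathcal K'=0$ and $\Pi\mathcal K=\frac12|D|^{-1}\Pi$. Consequently, the inverse exists nearby, and $\cT$ is smooth with values in the bounded operators on $L^2$.

By equivariance, the $j$-fold commutator of $\cT$ with $\de_\alpha$ is the $j$-th derivative of $\cT$ along the rotations of $(y,\beps,\blam)$. It is therefore a smooth function of $y\in C^{6+j}$. The choice $j=k+2$ gives the smoothness in $\fA_k$.

\medskip\noindent\textbf{Step 2. Expansion.} With $\ell_0=\log(8/\eps)-2$, we have
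\[
2\pi\hat K=\ell_0-\log|y-y'|+\frac\eps2(y_2+y_2')\big(\ell_0+1-\log|y-y'|\big)+\text{second-order terms}.
\]
For $y=e$, this yields $\Pi\mathcal K1=\frac\eps2(\ell_0+\frac32)\sin\alpha+O(\eps^2\ell^2)$. Since $\Pi\mathcal K'=O(\eps\ell)$, formula \eqref{T1exp} follows.
\end{proof}

In particular, $E_1$, $B$ and $E_2$ are smooth equivariant functions of $(\eta,\phi,\eta_\tau,\phi_\tau)$ and of the parameters $(c,\kappa,\beta,\beps,\blam,\boldsymbol g)$, with a fixed loss of derivatives.

\section{The approximate solution}

\begin{proposition}\label{P:app}
There exist admissible functions $\eta^\ap,\phi^\ap,c$ and a solution $a(\tau)$ of \eqref{kappa} with $3g\tau\eps^2\to2$, such that \eqref{main} holds up to negligible errors. Moreover, $\eta^\ap=O(\eps^2\ell^2)$, and $c$ satisfies \eqref{c}.
\end{proposition}

\begin{proof}
We replace $\de_\tau$ by $\kappa a\de_a$ and solve
\[
\Pi E_1=0,\qquad\Pi B=0,\qquad\int_{\text{inside }y}\hat r\,dy=\pi
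\]
in admissible series $\eta,\phi,c$, where $\eta$ is required to have no Fourier modes $\pm1$. The terms without a factor $\eps$ vanish, because the straight vortex is a solution for every $\beta$. Since $\kappa=-\beps\cdot c/2$, time derivatives raise the order in $\eps$ by at least two.

By \eqref{lin} and Proposition~\ref{P:T}, the linear part of the equations at $\eps=\beta=0$ is
\[
\mathcal L(\eta,\phi,c)=\Big(c\cdot e+\eta_\alpha+|D|\phi,\ \ -c\cdot e^\perp+\phi_\alpha-\Pi\eta,\ \ \int_\T\eta\,d\alpha\Big).
\]
The last entry determines the mean of $\eta$. On a mode $|m|\ge2$, the determinant of the first two entries is $|m|-m^2\ne0$. On the modes $\pm1$, the equations for data $f_1,f_2$ read $c\cdot e+\phi=f_1$ and $-c\cdot e^\perp+\phi_\alpha=f_2$. They have a unique solution, with
\begin{equation}\label{mode1}
2c\cdot e^\perp=\de_\alpha f_1-f_2 .
\end{equation}
Thus $\mathcal L$ is invertible on trigonometric polynomials, and its inverse preserves the spaces $\mathcal W_j$.

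The coefficient of $\eps^j\beta^k$ in the equations is $\mathcal L(\eta_{jk},\phi_{jk},c_{jk})$ plus an expression in the coefficients of lower total degree. This expression is a polynomial in $\ell$ of degree at most $j$ with values in $\mathcal W_j$. We can therefore solve by induction on $j+k$.

For $j=1$, only the modes $\pm1$ occur, so that $\eta_{1k}=0$. From \eqref{T1exp} and from $\hat H=1+\eps\sin\alpha+O(\eps^2)$ on the circle, we read off
\[
f_1=\eps\Big(\log\frac8\eps-\frac12\Big)\cos\alpha,\qquad f_2=-g\eps\cos\alpha+\beta\eps\sin\alpha .
\]
Now \eqref{mode1} gives the leading term in \eqref{c}. There is no term of order $\eps^2$ in $c$, because a vector has no even frequencies.

We sum the series by Borel's lemma and solve \eqref{kappa}, which reads $\de_\tau\eps^{-2}=3c_2/\eps=\frac32g+o(1)$. The three equations then hold up to negligible errors. Finally, $\int E_1\,d\alpha$ is the $\tau$-derivative of $\int\hat r\,dy$, so it is negligible as well.
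\end{proof}

From now on, the frame $(a,c)$ is fixed.

\section{The linearised equation}\label{S:lin}

We consider states $(\eta,\phi)=(\eta^\ap,\phi^\ap)+W$, where $W\in\F\times\F_0$ satisfies
\begin{equation}\label{class}
[W]_{d+2}\le\tau^{-10}.
\end{equation}
Here $d\ge10$ is a fixed integer, large enough for the finitely many losses of derivatives below. We suppose that $T$ is large, and in particular that $\beta\le1/2$. All constants are uniform in $W$.

For pairs $w=(\nu,\chi)$ of functions of zero mean, we study
\begin{equation}\label{L}
w_\tau=Lw+f,\qquad Lw=\big(-(V\nu)_\alpha-G\chi,\ \Pi(-V\chi_\alpha+A\nu)\big).
\end{equation}
The goal of this section is the following result.

\begin{proposition}\label{P:lin}
If $K$ and $T$ are large, then for every $f\in\F_0^2$, equation \eqref{L} has a unique solution $w\in\F_0^2$. For $n\ge1$, it satisfies
\[
\|w\|_n\le C_n\big(\|f\|_{n+3}+\|W\|_{n+d+3}\|f\|_2\big).
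\]
\end{proposition}

We introduce the multipliers $\Lambda=(A_0|D|)^{1/2}$ and $M=(A_0/|D|)^{1/2}$, and we set
\[
\xi=M^{1/2}\nu+iM^{-1/2}\chi,\qquad|w|=\|\xi\|_{L^2}.
\]
The quantity $|w|^2$ is the wave action. Uniformly in $\beta$, it holds that
\begin{equation}\label{weights}
M_m\sim|m|^{-1/2}+\beta^{1/2}|m|^{1/2},\qquad|m|^{1/2}\le\Lambda_m\lesssim(1+|m-n|)^{3/2}\Lambda_n .
\end{equation}
In particular, $\|w\|_{H^{-1/4}}\lesssim|w|\lesssim\|w\|_{H^{1/4}}$. The logarithmic time derivatives of $M$ and $\Lambda$ are $O(\tau^{-1})$, uniformly in $m$. We write $\xi_1$ for the coefficient of $e^{i\alpha}$ in $\xi$.

Since $A$ and $G$ are symmetric, the symplectic form
\[
\omega(w,\tilde w)=\int_\T(\nu\tilde\chi-\chi\tilde\nu)\,d\alpha=\Im\int_\T\overline\xi\,\tilde\xi\,d\alpha
\]
satisfies $\omega(Lw,\tilde w)+\omega(w,L\tilde w)=0$.

\subsection{The adiabatic invariant}

\begin{lemma}\label{L:action}
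There are norms $\mathcal N_\tau$, uniformly equivalent to $|\cdot|$, such that every smooth solution of \eqref{L} satisfies
\[
\Big|\frac d{d\tau}\mathcal N_\tau(w)\Big|\lesssim\tau^{-1}|w|+\tau^{-3/4}|\xi_1|+|f|
\]
for almost every $\tau$.
\end{lemma}

\begin{proof}
\textbf{Step 1. Straightening the transport.} We construct diffeomorphisms $\alpha=h(\tau,x)$ of $\T$ and a function $\Omega(\tau)$ with
\begin{equation}\label{h}
h_\tau+\Omega h_x=V(\tau,h).
\end{equation}
For the approximate solution, $V-1$ is admissible. We can then solve \eqref{h} in admissible series for $h-x$ and $\Omega-1$: at each order we have to solve $\de_xh_{jk}+\Omega_{jk}=f_{jk}$, which is possible in $\mathcal W_j$. Summing the series, we obtain functions $h^\ap$ and $\Omega$.

In the variable $x$ defined by $\alpha=h^\ap(\tau,x)$, the trajectories of the actual field $V$ solve $dx/d\tau=\Omega+V'$. The function $V'$ is negligible, and by \eqref{class} it is $O(\tau^{-10})$ together with as many derivatives as we need. Let $h'(\tau,x)$ be the position at time $\tau$ of the trajectory that is asymptotic to $s\mapsto x+\int_\tau^s\Omega$ as $s\to\infty$. Then $h'$ is smooth, and $h'-x=O(\tau^{-9})$ with the same derivatives. The composition $h=h^\ap\circ h'$ solves \eqref{h}.

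We now replace $(\nu,\chi)$ by $(h_x\,\nu\circ h,\ \Pi(\chi\circ h))$, and we transform $f$ in the same way. This changes the norm $|\cdot|$ only by a bounded factor. For $\nu$, this follows from \eqref{weights} and the boundedness of the substitution on $H^{\pm1/4}$, and for $\chi$ it follows by duality. The coefficient $\xi_1$ changes by $O(\eps\ell)|w|$. That is harmless, because $\tau^{-3/4}\eps\ell\lesssim\tau^{-1}$.

The new equation has the form \eqref{L} with $V=\Omega$. The new $G$ is the operator associated with the parametrised curve $y\circ h$. The new $A$ is again a symmetric differential operator $-\beta\de a_2\de+a_0$. By Section~\ref{S:series} and \eqref{class}, the functions $y\circ h-e$, $a_2-1$ and $a_0-1+\beta$ have property (P). In view of Proposition~\ref{P:T}, the real symmetric operators
\[
\hat A=A_0^{-1/2}(\Pi A-A_0)A_0^{-1/2},\qquad\hat G=|D|^{-1/2}(G-|D|)|D|^{-1/2}
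\]
thus have property (P) in $\fA_3$.

\medskip\noindent\textbf{Step 2. Complex form.} We set
\[
P=\tfrac12\Lambda^{1/2}(\hat A+\hat G)\Lambda^{1/2},\qquad Q=\tfrac12\Lambda^{1/2}(\hat A-\hat G)\Lambda^{1/2},\qquad H_\pm=\Lambda\mp\Omega D+P .
\]
Using $M|D|=A_0/M=\Lambda$, we rewrite the equation as
\begin{equation}\label{xi}
\xi_\tau=iH_+\xi+iQ\overline\xi+F,\qquad\overline\xi_\tau=-iH_-\overline\xi-iQ\xi+\overline F .
\end{equation}
The term $F$ contains $f$ and $\frac12M^{-1}M_\tau\overline\xi$, so that $\|F\|_{L^2}\lesssim|f|+\tau^{-1}|w|$. By \eqref{weights}, we may write $P=\Lambda P'$ and $Q=\Lambda Q'$, where $P'$ and $Q'$ have property (P) in $\fA_2$.

\medskip\noindent\textbf{Step 3. The Riccati equation.} We look for $Y\in\fA_2$ such that
\[
\mathcal R:=H_+Y+YH_-+Q+YQY
\]
is small. Let $I$ be the set of pairs of non-zero integers with $|m-n|\le2$ and $(m,n)\ne(1,-1)$. We define
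\[
\Delta_{mn}=\Lambda_m+\Lambda_n-\Omega\,(m-n)\,\mathbf 1_I(m,n).
\]
We always have $\Lambda_m+\Lambda_n\ge2$. If $(m,n)\in I$ and $m-n=2$, then one of $|m|,|n|$ is at least $3$, and hence $\Lambda_m+\Lambda_n\ge1+\sqrt3$. As $\Omega$ is close to $1$, we conclude that $\Delta_{mn}\gtrsim\Lambda_m+\Lambda_n$.

We claim that the bilinear map
\[
\fb(Y,Y')_{mn}=(Y\Lambda Y')_{mn}/\Delta_{mn}
\]
is bounded on $\fA_2$. Indeed, for an intermediate index $l$, let $j=1+|m-l|$ and $j'=1+|l-n|$. By \eqref{weights},
\[
(1+|m-n|)^2\frac{\Lambda_l}{\Delta_{mn}}\lesssim\max(j,j')^2\min(j,j')^{3/2}\le j^2j'^2,
\]
which proves the claim. In the same way, $\de_\tau\fb$ has norm $O(\tau^{-1})$. Moreover, $\fb$ adds frequencies. By the contraction principle, the equation
\[
Y=-\fb(1,Q')-\fb(1,P'Y)-\fb(Y,P')-\fb(Y,Q'Y)
\]
has a solution of size $O(\eps\ell)$ in $\fA_2$. Inserting the equation once into itself, and differentiating it in $\tau$, we see that $Y$ has property (P).

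By construction, $\mathcal R_{mn}=0$ on $I$, and $\mathcal R_{mn}=-\Omega(m-n)Y_{mn}$ outside of $I$. According to (P), the entries with $|m-n|>2$ form a bounded operator of norm $O(\tau^{-8/7})$. The remaining entry $\mathcal R_{1,-1}$ is $O(\eps^2\ell^2)$, and it acts on $(\overline\xi)_{-1}=\overline{\xi_1}$. Therefore,
\begin{equation}\label{R}
\|\mathcal R\overline\xi\|_{L^2}\lesssim\tau^{-3/4}|\xi_1|+\tau^{-8/7}|w|,\qquad\|\mathcal RY^*\|_{L^2\to L^2}\lesssim\tau^{-8/7}.
\end{equation}

\medskip\noindent\textbf{Step 4. Conclusion.} We set
\[
\zeta=\xi-Y\overline\xi,\qquad J=(1-YY^*)^{-1}\in\fA_2,\qquad\mathcal N_\tau(w)^2=\langle J\zeta,\zeta\rangle .
\]
As $Y$ is small, $\mathcal N_\tau(w)\sim|w|$. Elements of $\fA_2$ preserve the domain of $|D|+\Lambda$, which justifies the following computation. From \eqref{xi}, we obtain
\[
\zeta_\tau=i(H_++YQ)\zeta+i\mathcal R\overline\xi+F-Y\overline F-Y_\tau\overline\xi .
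\]
By the definition of $\mathcal R$,
\[
(H_++YQ)(1-YY^*)=S-\mathcal RY^*,\qquad S:=H_++YQ+QY^*+YH_-Y^* .
\]
The operator $S$ is symmetric, and thus $\Re\langle iJSJ\zeta,\zeta\rangle=0$. It remains that
\[
\frac d{d\tau}\mathcal N_\tau(w)^2=2\Re\big\langle i\mathcal R\overline\xi-i\mathcal RY^*J\zeta+F-Y\overline F-Y_\tau\overline\xi,\ J\zeta\big\rangle+\langle J_\tau\zeta,\zeta\rangle .
\]
The lemma follows from \eqref{R}, the bound on $F$, and $\|Y_\tau\|_{\fA_2}\lesssim\tau^{-1}$.
\end{proof}

\subsection{The translation modes}

\begin{lemma}\label{L:low}
There are norms $\mathcal E_\tau$ with $|w|\lesssim\mathcal E_\tau(w)\lesssim\tau^2|w|$, such that every smooth solution of \eqref{L} satisfies
\begin{equation}\label{gron}
\Big|\frac d{d\tau}\mathcal E_\tau(w)\Big|\lesssim\tau^{-1}\mathcal E_\tau(w)+\tau^2|f| .
\end{equation}
In particular, there is a number $\mu_0$ such that for all $\mu\ge\mu_0$ and $w\in\F_0^2$,
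\begin{equation}\label{low}
\sup\tau^\mu|w|\lesssim\sup\tau^{\mu+3}|f| .
\end{equation}
\end{lemma}

\begin{proof}
We translate the approximate solution in $z$ and in $t$. The corresponding variations are $(\delta X,\delta\phi)=(e_z,0)$ and $(X_t,\phi_t)$. Their good unknowns are
\[
s_1=a^{-1}\,\Pi\big(\hat rN_1,\,-v_1\big),\qquad s_2=a^{-2}\,\Pi\big(\hat r\,\dot y\cdot N,\ \phi_\tau-v\cdot\dot y\big),
\]
evaluated at the approximate solution. Here the projection has only a negligible effect on the first components, whose integrals are proportional to the variations of the volume.

By the invariance of the equations, both variations change $\bar E_1$ and $\Pi\bar B$ by negligible amounts. We can make them radial by adding tangential variations of polynomial size. By Lemma~\ref{L:tan}, this does not affect $s_j$, and the change of the residuals remains negligible. Hence, by \eqref{lin}, $s_1$ and $s_2$ solve the homogeneous equation \eqref{L} for $W=0$ up to negligible errors. For general $W$, it follows from \eqref{class} that
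\[
|\de_\tau s_j-Ls_j|\lesssim\tau^{-9},\qquad|s_j|\lesssim\tau^{1/6}.
\]
The pairings $\omega_j=\omega(s_j,w)$ thus satisfy
\begin{equation}\label{om}
|\de_\tau\omega_j|\lesssim\tau^{1/6}|f|+\tau^{-9}|w| .
\end{equation}

The complex variables $\xi$ that belong to $s_1$ and $s_2$ are
\[
a^{-1}\big(e^{i\alpha}+O(\eps\ell)\big)\qquad\text{and}\qquad a^{-2}\big((c_1-ic_2)e^{i\alpha}+O(\eps^2\ell^2)\big).
\]
Consequently,
\[
a\,\omega_1=2\pi\Im\xi_1+O(\eps\ell)|w|,\qquad a^2\omega_2=2\pi(c_1\Im\xi_1+c_2\Re\xi_1)+O(\eps^2\ell^2)|w| .
\]
Since $c_1=O(\eps\ell)$ and, thanks to gravity, $c_2\sim\eps$, we deduce that
\[
|\xi_1|\lesssim\eps\ell^2|w|+\tau^{1/4}(|\omega_1|+|\omega_2|).
\]
Together with Lemma~\ref{L:action} and \eqref{om}, this proves \eqref{gron} for
\[
\mathcal E_\tau(w)=\mathcal N_\tau(w)+\tau(|\omega_1|+|\omega_2|).
\]
For $w\in\F_0^2$, Gronwall's lemma yields $|w(\tau)|\lesssim\int_\tau^\infty(s/\tau)^Cs^2|f(s)|\,ds$. This implies \eqref{low} with $\mu_0=C+1$.
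\end{proof}

\subsection{Higher derivatives}\label{S:high}

We return to the variable $\alpha$ and set $|w|_+=\|(|D|+\Lambda)\xi\|_{L^2}$. By $L^{(i,j)}$ we denote the $i$-th time derivative of the $j$-fold commutator of $L$ with $\de_\alpha$.

\begin{lemma}\label{L:ell}
It holds that
\begin{gather}
|w|_+\lesssim|Lw|+\tau|w|,\label{ell}\\
|L^{(1,0)}w|\lesssim\tau^{-1}|w|_+,\qquad|L^{(i,j)}w|\le C_{ij}\,(1+[W]_{i+j+d})\,|w|_+ .\label{comm}
\end{gather}
Moreover, the coefficient $\xi_1$ of $Lw$ is bounded by $C|w|$.
\end{lemma}

\begin{proof}
In terms of $\xi$, the operator $L$ is the sum of $i(\Lambda-D)$, of operators $P$ and $Q$ as in \eqref{xi}, and of the transport by $V-1$. By \eqref{weights}, the last three are bounded by $C\eps\ell|w|_+$, and the time derivative of $L$ is bounded by $C\tau^{-1}|w|_+$. The second bound in \eqref{comm} follows from Lemma~\ref{L:chain}.

For \eqref{ell}, it remains to check that $|m|+\Lambda_m\lesssim|\Lambda_m-m|+\tau$. If $\sigma=0$, this is clear from $\Lambda_m=|m|^{1/2}$. If $\sigma>0$, then $\Lambda_m\ge2|m|$ for $|m|\ge4/\beta$, whereas $|m|+\Lambda_m\lesssim1/\beta\lesssim\tau$ for the other modes.

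The last claim follows from $\omega(Lw,\tilde w)=-\omega(w,L\tilde w)$, where $\tilde w$ corresponds to $e^{i\alpha}$ or $ie^{i\alpha}$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{P:lin}]
In Steps 1--3, we derive the estimate for a solution $w\in\F_0^2$. We fix $n\ge2$ and write
\[
|w|_n(\tau)=\max_{i+j\le n}\ \sup_{\tau\le s\le\tau+1}|\de_s^i\de_\alpha^jw(s)| .
\]
These norms obey the usual interpolation inequalities, and $[w]_{n-1}\le C_n|w|_n\le C_n'[w]_{n+1}$.

\medskip\noindent\textbf{Step 1. Lower-order terms.} Let $\mathcal Z(\tau)$ be the sum of $|w|_{n-1}$ and of all terms
\[
(1+[W]_{k+d})\sup_{[\tau,\tau+1]}|\de^pw|_+\qquad\text{with }k\ge1,\quad p\le n-2,\quad k+p\le n,
\]
where $\de^p$ is any derivative of order $p$ in $(\tau,\alpha)$. We claim that for every $\delta>0$,
\begin{equation}\label{Z}
\tau^2\mathcal Z\le\delta|w|_n+C_{n,\delta}\,\Theta\,|w|_0,\qquad\Theta:=\tau^{4n}+[W]_{n+d+2}.
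\end{equation}
Since $|m|+\Lambda_m\lesssim|m|^{3/2}$, interpolation gives
\[
|\de^pw|_+\le C_n|w|_0^{\vartheta}|w|_n^{1-\vartheta},\qquad n\vartheta=n-p-\tfrac32\ge(k-2)_++\tfrac12 .
\]
By \eqref{class} and interpolation, $1+[W]_{k+d}\le C_n\Theta^{(k-2)_+/n}$. Moreover, $\tau^2\le\Theta^{1/(2n)}$. The corresponding term in $\tau^2\mathcal Z$ is thus bounded by $C_n(\Theta|w|_0)^\vartheta|w|_n^{1-\vartheta}$, and we apply Young's inequality. The term $|w|_{n-1}$ is treated in the same way, with $\vartheta=1/n$.

\medskip\noindent\textbf{Step 2. Trading space derivatives for time derivatives.} Let $i+j=n-1$. We apply $\de_\tau^i\de_\alpha^j$ to \eqref{L}. By \eqref{comm}, all commutator terms are controlled by $\mathcal Z$. Hence, \eqref{ell} gives
\begin{equation}\label{trade}
|\de_\tau^i\de_\alpha^jw|_+\le C|\de_\tau^{i+1}\de_\alpha^jw|+C_n\big(|f|_n+\tau\mathcal Z\big),
\end{equation}
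where $C$ is independent of $n$. The left-hand side controls $|\de_\tau^i\de_\alpha^{j+1}w|$. By induction on $j$, and with $w^{(n)}=\de_\tau^nw$,
\begin{equation}\label{all}
|w|_n\le C_n\Big(\sup_{[\tau,\tau+1]}|w^{(n)}|+|f|_n+\tau\mathcal Z\Big).
\end{equation}

\medskip\noindent\textbf{Step 3. Time derivatives.} The function $w^{(n)}$ solves \eqref{L} with the source
\[
\de_\tau^nf+nL^{(1,0)}w^{(n-1)}+\sum_{i=2}^n\binom ni L^{(i,0)}w^{(n-i)}.
\]
By \eqref{comm} and by \eqref{trade} with $j=0$, this source is bounded by $Cn\tau^{-1}|w^{(n)}|+C_n(|f|_n+\tau\mathcal Z)$. Furthermore, $w^{(n)}-Lw^{(n-1)}$ is bounded by $C_n(|f|_n+\mathcal Z)$. By the last claim of Lemma~\ref{L:ell}, so is the coefficient $\xi_1$ of $w^{(n)}$.

We apply Lemma~\ref{L:action} to $w^{(n)}$ and integrate from $\tau$ to $\infty$. This yields
\[
\sup\tau^{Kn}|w^{(n)}|\le\frac{C_*}{K}\sup\tau^{Kn}|w^{(n)}|+C_n\sup\tau^{Kn}\big(\tau|f|_n+\tau^2\mathcal Z\big),
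\]
where $C_*$ depends neither on $n$ nor on $K$. We fix $K\ge\max(2C_*,\mu_0,1)$ and absorb the first term on the right-hand side. Then we use \eqref{all} and \eqref{Z} with a small $\delta$, and we arrive at
\[
\sup\tau^{Kn}|w|_n\le C_n\Big(\sup\tau^{Kn+1}|f|_n+\sup\tau^{(K+4)n}|w|_0+\|W\|_{n+d+2}\sup|w|_0\Big).
\]
By \eqref{low} and \eqref{interp}, we obtain
\[
\sup\big(\tau^{Kn}|w|_n+\tau^{(K+4)n}|w|_0\big)\le C_n\big(\|f\|_{n+2}+\|W\|_{n+d+2}\|f\|_2\big).
\]
By interpolation, the left-hand side controls $\|w\|_{n-1}$. This is the asserted estimate, and it implies uniqueness.

\medskip\noindent\textbf{Step 4. Existence.} Functions that vanish for large $\tau$ are dense in $\F_0$. In view of the estimate, it suffices to consider such $f=(f_1,f_2)$. We pass to the variable $x-\int_T^\tau\Omega$ from the proof of Lemma~\ref{L:action}, in which there is no transport. Eliminating $\chi$, we obtain the abstract wave equation
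\[
\de_\tau\big(G^{-1}(\nu_\tau-f_1)\big)+\Pi A\nu+f_2=0
\]
on a compact time interval. On functions of zero mean, $G^{-1}$ is a symmetric coercive form on $H^{-1/2}$. The form $A$ is symmetric and coercive on $H^1$ if $\sigma>0$, and on $L^2$ if $\sigma=0$. Both depend smoothly on $\tau$.

We apply Galerkin's method to the equation and its time derivatives, as in \cite[Chapter 3, Section 8]{LionsMagenes}. It yields a solution that vanishes for large $\tau$ and whose time derivatives all lie in the energy space. The relations $G\chi=f_1-\nu_\tau$ and $\Pi A\nu=\chi_\tau-f_2$, together with the ellipticity of $G$ and $A$, then give smoothness in space.
\end{proof}

\section{Proof of the main theorem}

\subsection{The Nash--Moser theorem}

We use the following form of the inverse function theorem \cite[Theorems II.3.1.1 and III.1.1.1]{Hamilton}. Let $\mathcal P$ be a smooth tame map from an open subset $\mathcal U$ of a tame Fr\'echet space to a tame Fr\'echet space. Suppose that $d\mathcal P(W)$ is invertible for every $W\in\mathcal U$, and that $(W,f)\mapsto d\mathcal P(W)^{-1}f$ is continuous and tame. Then $\mathcal P$ is locally invertible.

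Let $\mathcal U=\{W\in\F\times\F_0:\|W\|_{d+2}<1\}$, so that \eqref{class} holds on $\mathcal U$. We write $E=(E_1,\Pi E_2)$ and $U^\ap=(\eta^\ap,\phi^\ap)$, and we define
\[
\mathcal P(W)=E(U^\ap+W)-E(U^\ap).
\]
All derivatives of $U^\ap$ and of the parameters are bounded. Hence, the estimates of Lemma~\ref{L:chain} hold uniformly in $\tau$. Multiplying them by the weights and using \eqref{interp}, we see that $\mathcal P:\mathcal U\to\F\times\F_0$ is a smooth tame map.

By \eqref{lin}, the equation $d\mathcal P(W)(\delta\eta,\delta\phi)=f$ is equivalent to
\[
\nu_\tau+(V\nu)_\alpha+G\chi=f_1,\qquad\Pi(\chi_\tau+V\chi_\alpha-A\nu)=f_2-\Pi\Big(\frac{v\cdot e}{\hat r(1+\eta)}f_1\Big).
\]
The changes of the unknowns and of the data are tame, and so are their inverses. The first equation determines the mean value $\langle\nu\rangle=-\int_\tau^\infty\langle f_1\rangle$, which depends tamely on $f_1$. Once this mean is moved to the right-hand side, the system has the form \eqref{L}. By Proposition~\ref{P:lin}, $d\mathcal P(W)$ has a tame inverse. Its continuity in $(W,f)$ follows from the tame estimate and the resolvent identity.

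Therefore, the image of $\mathcal P$ contains a neighbourhood of $0$. By Proposition~\ref{P:app}, $E(U^\ap)$ is negligible. Let $\theta$ be a smooth function with $\theta=0$ on $(-\infty,1]$ and $\theta=1$ on $[2,\infty)$. Then $\theta(\tau/T')E(U^\ap)$ tends to $0$ in $\F\times\F_0$ as $T'\to\infty$. For large $T'$, we thus find $W\in\mathcal U$ with
\[
\mathcal P(W)=-\theta(\tau/T')E(U^\ap).
\]
The pair $(\eta,\phi)=U^\ap+W$ solves $E_1=0$ and $\Pi B=0$ for $\tau\ge2T'$. Its volume is constant, and hence equal to its limit as $\tau\to\infty$. This is the last equation in \eqref{main}. We rename $2T'$ as $T$.

\subsection{Asymptotic formulas}

Since $W$ is negligible, the first assertion of Theorem~\ref{T2} follows from Proposition~\ref{P:app}.

To deduce Theorem~\ref{T1}, we note that $dt=a^2d\tau$ with $a\sim\tau^{-1/6}$, so that $t\to\infty$ as $\tau\to\infty$. Moreover, $d(Z,R)/dt=c/a$. By \eqref{c},
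\[
\frac{dR^2}{dt}=\frac{2c_2}{\eps}=g+O(\eps^2\ell^3).
\]
Thus $R\sim t^{1/2}$ and $\eps^2=R^{-3}\sim t^{-3/2}$, and the error is integrable. After a shift of the time origin, we obtain $R^2=gt+O(t^{-1/2}\log^3t)$. Similarly,
\[
\frac{dZ}{dt}=\frac1{2R}\Big(\log\frac{8R}a-\frac12+\sigma a\Big)+O(a^8\ell^3),
\]
where $a^8\sim t^{-2}$. These are \eqref{lawR} and \eqref{lawZ} for $\Gamma=2\pi$ and $\Vol=2\pi^2$, and the general case follows by scaling. The bound on $\eta$ is the one in Theorem~\ref{T2}. As $\eta$ and $\eps$ are small, the surface is an embedded torus. The velocity and the pressure are smooth up to the boundary by elliptic regularity for \eqref{psi}.

\subsection{Uniqueness and the linearised flow}

Let $U^\ap+W$ and $U^\ap+W'$ be two solutions with negligible $W$ and $W'$. We restrict them to $[T,\infty)$, where $T$ is so large that both lie in $\mathcal U$. By Taylor's formula, $d\mathcal P(W)(W'-W)$ is quadratic in $W'-W$. The tame estimates hold with constants independent of $T$. For a fixed large $n$ and all large $T$, they give
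\[
\|W'-W\|_n\le C\|W'-W\|_{3n}\|W'-W\|_n .
\]
The factor $\|W'-W\|_{3n}$ tends to zero as $T\to\infty$. Hence $W'=W$ for large $\tau$, which is the second assertion of Theorem~\ref{T2}.

For a solution of the linearised equations, the mean $\langle\nu\rangle$ is constant by \eqref{lin}. The pair $w=(\Pi\nu,\Pi\chi)$ solves \eqref{L} with $|f|\lesssim|\langle\nu\rangle|$. We integrate \eqref{gron} forward in time and use $\|w\|_{H^{-1/4}}\lesssim|w|\lesssim\|w\|_{H^{1/4}}$. This proves the third assertion.\qed

\begin{thebibliography}{99}
\bibitem{Alinhac} S. Alinhac, Existence d'ondes de rar\'efaction pour des syst\`emes quasi-lin\'eaires hyperboliques multidimensionnels. \emph{Comm. Partial Differential Equations} 14 (1989), 173--230.
\bibitem{BBHM} P. Baldi, M. Berti, E. Haus and R. Montalto, Time quasi-periodic gravity water waves in finite depth. \emph{Invent. Math.} 214 (2018), 739--911.
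\bibitem{CWW} R. M. Chen, S. Walsh and M. H. Wheeler, Finite-time self-similar implosion of hollow vortices. arXiv:2506.04093.
\bibitem{Coll} \emph{Colliding Euler vortex rings and optimal vorticity growth}. Preprint, arXiv:2612.10609.
\bibitem{DPMP} J. D\'avila, M. del Pino, M. Musso and S. Parmeshwar, Global in time vortex configurations for the 2D Euler equations. arXiv:2310.07238.
\bibitem{DIPP} Y. Deng, A. D. Ionescu, B. Pausader and F. Pusateri, Global solutions of the gravity-capillary water-wave system in three dimensions. \emph{Acta Math.} 219 (2017), 213--402.
\bibitem{EM} D. G. Ebin and J. Marsden, Groups of diffeomorphisms and the motion of an incompressible fluid. \emph{Ann. of Math.} 92 (1970), 102--163.
\bibitem{Fraenkel} L. E. Fraenkel, On steady vortex rings of small cross-section in an ideal fluid. \emph{Proc. Roy. Soc. London A} 316 (1970), 29--62.
\bibitem{GNS} B. Gebhard, L. Niebel and C. Seis, On Leonardo da Vinci's paradox. arXiv:2609.26283.
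\bibitem{GMS} P. Germain, N. Masmoudi and J. Shatah, Global solutions for the gravity water waves equation in dimension 3. \emph{Ann. of Math.} 175 (2012), 691--754.
\bibitem{GJZ} D. Guo, I.-J. Jeong and L. Zhao, Global dynamics of a single vortex ring. arXiv:2602.20131.
\bibitem{Hamilton} R. S. Hamilton, The inverse function theorem of Nash and Moser. \emph{Bull. Amer. Math. Soc.} 7 (1982), 65--222.
\bibitem{HS} Y. Han and C. Seis, Non-existence of thick bubble rings at low Weber numbers. arXiv:2603.24217.
\bibitem{Hicks} W. M. Hicks, On the steady motion and small vibrations of a hollow vortex. \emph{Philos. Trans. Roy. Soc. London} 175 (1884), 161--195.
\bibitem{Lannes} D. Lannes, Well-posedness of the water-waves equations. \emph{J. Amer. Math. Soc.} 18 (2005), 605--654.
\bibitem{LionsMagenes} J.-L. Lions and E. Magenes, \emph{Non-homogeneous boundary value problems and applications I}. Springer, 1972.
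\bibitem{LM} T. S. Lundgren and N. N. Mansour, Vortex ring bubbles. \emph{J. Fluid Mech.} 224 (1991), 177--196.
\bibitem{LY} T. Luo and S. Yang, Cavity collapse and kinetic energy concentration in three-dimensional free-boundary Euler flow. arXiv:2610.23605.
\bibitem{MNS} D. Meyer, L. Niebel and C. Seis, Steady bubbles and drops in inviscid fluids. arXiv:2503.05503.
\bibitem{MS} D. Meyer and C. Seis, Steady ring-shaped vortex sheets. \emph{J. Eur. Math. Soc.} (2026), DOI 10.4171/JEMS/1757; arXiv:2409.08220.
\bibitem{MRT} M. Ming, F. Rousset and N. Tzvetkov, Multi-solitons and related solutions for the water-waves system. \emph{SIAM J. Math. Anal.} 47 (2015), 897--954.
\bibitem{Pedley} T. J. Pedley, The toroidal bubble. \emph{J. Fluid Mech.} 32 (1968), 97--112.
\bibitem{RR} V. P. Ruban and J. Juul Rasmussen, Toroidal bubbles with circulation in ideal hydrodynamics. A variational approach. arXiv:physics/0306029.
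\bibitem{Turner} J. S. Turner, Buoyant vortex rings. \emph{Proc. Roy. Soc. London A} 239 (1957), 61--75.
\bibitem{WD} J. K. Walters and J. F. Davidson, The initial motion of a gas bubble formed in an inviscid liquid. Part 2. \emph{J. Fluid Mech.} 17 (1963), 321--336.
\bibitem{Wu} S. Wu, Global wellposedness of the 3-D full water wave problem. \emph{Invent. Math.} 184 (2011), 125--220.
\end{thebibliography}
\end{document}
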